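\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\oeta}{\overline\eta}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Subpolynomial growth of eta invariants\\ in arbitrary adiabatic limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

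\begin{abstract}
We study the twisted Dirac operator $D_t$ of the metric $g+t^{-2}f^*g^M$, where
$f:N\to M$ is an arbitrary smooth map. The fibers may be singular and nothing is
assumed about the kernels of the fiberwise operators. We show that the real-valued
eta invariant of $D_t$ and the number of its eigenvalues of size $O(t)$ are
$O(t^{-\eps})$ for every $\eps>0$. For the eta invariant this is optimal, already
for torus fibrations over the circle. For real-analytic data the bounds become
powers of $|\log t|$. The proofs rest on a B\'ezout-type theorem: the number of
low eigenvalues of a Dirac operator with a semialgebraic mass term is polynomial
in the complexity of the mass, in its rank and in the logarithm of its size.
\end{abstract}

\section{Introduction}

The eta invariant of Atiyah, Patodi and Singer \cite{aps} has a fractional part
and an integer part, and the two behave very differently. When a Dirac operator
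is deformed, the fractional part changes by the integral of a characteristic form.
The integer part records the eigenvalues which cross zero, and no local formula
detects it.

The difference is particularly visible in the adiabatic limit, where the base of a
fibration $N\to M$ is stretched by a factor $t^{-1}$. For $M=S^1$, Witten
\cite{wit} predicted that the exponentiated eta invariant tends to the holonomy of
the determinant line bundle. This was proved by Bismut and Freed \cite{bf} and by
Cheeger \cite{ch}. Moroianu \cite{mor} extended the result to all first order
elliptic families. He controls the eta invariant itself, and indeed the whole eta
function, when the family is invertible, and its exponential when it is not.

Results on the real-valued invariant have always come with a hypothesis on the
fibers. Over a general base, Bismut and Cheeger \cite{bc} compute the limit for
invertible families. Dai \cite{dai} allows kernels which form a vector bundle,
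provided the kernel of the total operator stabilizes. Wittmann \cite{witt}
constructs the eta form when one simple eigenvalue crosses zero transversally.
Nelson \cite{nel} has recently treated invertible families on fibers with boundary.
Such hypotheses exclude many families; for instance, with odd-dimensional fibers
the kernel must jump whenever the families index is nonzero. For a general
fibration the metrics have bounded geometry, so the volume estimate of Cheeger and
Gromov \cite{cg,ram} gives
$$\eta(D_t)=O(t^{-\dim M}).$$

We prove that the true exponent is zero. In all dimensions, and with no assumption
on the kernels,
$$\eta(D_t)=O(t^{-\eps})\quad\text{for every }\eps>0$$
(Theorem \ref{eta}). The fibration may even be replaced by an arbitrary smooth
map, in which case the curvature need not stay bounded. No better bound holds in
general, since every subpolynomial rate of divergence is exceeded by an example in
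Witten's original setting (Theorem \ref{sharp}). For real-analytic data the growth
is at most a power of $|\log t|$.

Behind this lies a bound on the number of small eigenvalues (Theorem \ref{count}),
which reduces to a question about a flat Dirac operator with a large anticommuting
potential $V$. Such operators go back to \cite{witm}. Their low eigenfunctions
concentrate where $V$ is not invertible, and they have been analyzed under
nondegeneracy or constant rank conditions on that locus \cite{pr,mar,par}. We show
(Theorem \ref{bez}) that if $V$ is semialgebraic of complexity $\ell$, rank $r$
and size $T$, then the number of bounded eigenvalues on a unit cube is at most
$$(\ell+r+\log T)^C,$$
however degenerate the locus is. The exponent $C$ depends only on the dimension.
One consequence is an analogue for harmonic spinors of the Milnor--Thom bound on
Betti numbers (Corollary \ref{alg}).

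Counting boxes in phase space, as Fefferman and Phong do for scalar polynomial
potentials \cite{fef}, leaves a power of $T$ when the degeneracy locus has positive
dimension. One must show that low eigenfunctions cannot oscillate along that
locus. We do this by a descending induction on the dimension of a singular set. At
each step the equation reduces, near most points of the set, to a system of
polynomial size along it. The Clifford relations, applied to a suitable Lipschitz
vector field, show that this system is elliptic.

Several ingredients are borrowed. The passage from smooth to semialgebraic data is
Yomdin's \cite{yom}. Lemma \ref{joint} is an elementary relative of the
Yomdin--Gromov parametrization \cite{yom,gro}, whose polynomial form is due to
Binyamini and Novikov \cite{bn}. Our vector fields are quantitative versions of
those in the Lipschitz stratifications of Mostowski and Parusi\'nski
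\cite{mos,paru}, and we obtain them from the selection theorem of Fefferman and
Shvartsman \cite{fs}.

The paper is organized as follows. Section \ref{prelim} fixes the notation. Section
\ref{tame} introduces a class of functions which is stable under the operations of
the induction, and Section \ref{lip} constructs the vector fields. The local bound
is proved in Section \ref{mass} and transferred to submanifolds in Section
\ref{sub}. The adiabatic estimates are proved in Section \ref{upper} and their
optimality in Section \ref{div}. Section \ref{rem} lists what remains open.

\section{Preliminaries}\label{prelim}

Let $(N,g)$ be a closed Riemannian spin manifold, $E\to N$ a Hermitian bundle with
a unitary connection, and $f:N\to M$ a smooth map to a closed Riemannian manifold.
For $0<t\le\frac12$ let $D_t$ be the Dirac operator, twisted by $E$, of the metric
\begin{equation}\label{gt}
g_t:=g+t^{-2}f^*g^M .
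\end{equation}
If $f$ is a Riemannian submersion this is the usual adiabatic family, up to a
change of parameter. We write $\eta(D_t)$ for the eta invariant and
$\oeta:=\eta+\dim\ker$. The number of eigenvalues of $D_t$ in
$[-\lambda t,\lambda t]$, with multiplicity, is denoted $\cN_t(\lambda)$. Our aim is
to show that $\cN_t(\lambda)$ obeys the Weyl upper bound of the base, up to a
subpolynomial factor, and to deduce the bound on $\eta(D_t)$.

The local model is the following. Let $\gamma_1,\dots,\gamma_n$ be Hermitian
$r\times r$ matrices with $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}$. A
\emph{mass} of rank $r$ is a bounded function $V$ on a subset of $\R^n$ whose values
are Hermitian matrices anticommuting with every $\gamma_j$. We set
$$D:=-i\sum_j\gamma_j\partial_j+V.$$
A vector field $X$ acts on $\C^r$-valued functions by differentiation. With
$\gamma(X):=\sum X_l\gamma_l$ we have
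\begin{equation}\label{anti}
D\gamma(X)+\gamma(X)D=-2iX-i\sum_{j,l}(\partial_jX_l)\gamma_j\gamma_l .
\end{equation}
The essential point is that $V$ does not appear on the right.

A semialgebraic set has \emph{complexity} at most $\ell$ (we always take
$\ell\ge2$) if it is a Boolean combination of sign conditions on at most $\ell$
real polynomials of degree at most $\ell$. The complexity of a function is that of
its graph, and matrices are treated entry by entry. The number of variables will
always be bounded in terms of $n$. In this situation, $\ell$ sets of complexity
$\ell$ admit a common cylindrical decomposition into $\ell^C$ cells of complexity
$\ell^C$ \cite[Chapters 5 and 11]{bpr}. We use the following consequences freely.
\begin{itemize}
\item A first order formula in boundedly many variables, built from $\ell$ such
sets, defines a set of complexity $\ell^C$. The same bound holds for connected
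components and for choice functions.
\item The finite fibers of a projection of such a set have at most $\ell^C$ points.
\item The frontier of a semialgebraic set, its singular locus, and the locus where
a semialgebraic function is not analytic have smaller dimension.
\end{itemize}

\section{Tame functions}\label{tame}

In Sections \ref{tame}--\ref{mass} the dimension $n$ is fixed and $L$ is a
parameter, large in terms of $n$. The letters $c,C$ denote positive constants
depending only on $n$, and $a\asymp b$ means $ca\le b\le Ca$. The letter $P$
denotes a quantity of the form $L^C$. All of these may change from one occurrence to
the next.

A list is \emph{short} if it has at most $P$ members, and estimates on its members
are understood to be uniform. A semialgebraic set or function is \emph{simple} if
its complexity is at most $P$. A closed simple subset of $\R^k$ of dimension less
than $k$ is \emph{thin}. All functions live on a fixed large cube, and partially
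defined semialgebraic functions are extended by zero.

\begin{definition}
A function $\varphi$ is \emph{tame} if $|\varphi|\le e^P$ and, for every $S\ge1$,
it is uniformly within $e^{-S}$ of a semialgebraic function of complexity at most
$(LS)^C$. It is \emph{$C^j$-tame} if it is of class $C^j$ and its derivatives of
order at most $j$ are tame.
\end{definition}

\begin{lemma}\label{der}
Let $\varphi:\R^k\to[-1,1]$ be semialgebraic of complexity $\ell$, and $m\ge1$.
There is a closed semialgebraic set $Z$, of dimension less than $k$ and complexity
at most $(\ell m)^C$, such that $\varphi$ is analytic outside $Z$ and
$$|\partial_b^j\varphi(y)|\le\Big(\frac{4j}{\dist(y,Z)}\Big)^j,
\qquad 1\le j\le m,\quad 1\le b\le k.$$
If $\varphi$ depends semialgebraically on parameters, then so does $Z$.
\end{lemma}
\begin{proof}
On each open cell of a suitable decomposition, $\varphi$ is a simple root of an
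equation $R(y,u)=0$. By induction,
$\partial_b^j\varphi=R_j(y,\varphi)/(\partial_uR)^{2j-1}$ with
$\deg R_j\le Cj\deg R$. We can therefore choose $Z$ so that the derivatives
$\partial_b^{j+1}\varphi$, $j\le m$, have locally constant sign outside $Z$. The
same construction works with parameters.

Let $d=\dist(y,Z)$. Then $\partial_b^j\varphi$ is monotone on the segment of
half-length $d$ through $y$ in the $b$-th direction. A $j$-th finite difference
with step $d/2j$ provides, on each side of $y$, a point where
$|\partial_b^j\varphi|\le(4j/d)^j$. Monotonicity gives the bound at $y$.
\end{proof}

The sum of $q$ algebraic functions can have degree exponential in $q$. The next
lemma shows that this difficulty disappears when a small error is allowed.

\begin{lemma}\label{joint}
Let $\varphi_1,\dots,\varphi_q$ be semialgebraic functions of complexity $\ell$ on
a cube in $\R^k$, with $|\varphi_i|\le1$, and let $S\ge1$. There exist a
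semialgebraic map $s$ into $[0,1]^k$ and a semialgebraic partition of the cube such
that, on each piece, every $\varphi_i$ is within $e^{-S}$ of a polynomial in $s$.
The number of pieces, the complexities and the degrees are at most $(\ell qS)^C$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Write the variables as
$(y,x)$ with $x\in\R$. Split the cube into graphs over $y$, to which the induction
hypothesis applies, and bands between graphs. We arrange that on each band all the
$\varphi_i$ are $C^1$ in $x$, and that one fixed function $\xi$ among
$x,\varphi_1,\dots,\varphi_q$ has the largest $x$-derivative in absolute value.
Then $\varphi_i=g_i(y,\xi)$, where $g_i$ is $1$-Lipschitz in $\xi$.

Let $m$ be an integer of size $CS$. Cut the $\xi$-interval at the points given by
Lemma \ref{der} for all the $g_i(y,\cdot)$. Divide each resulting interval, in fixed
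proportions, into two end pieces of relative length $2^{-m}$ and $O(m)$ inner
pieces, each at least $100$ times shorter than its distance to the endpoints. Let
$s_k\in[0,1]$ be the affine coordinate on a piece.

On an end piece, $g_i$ is within $C2^{-m}$ of its value at the midpoint. On an
inner piece, Lemma \ref{der} shows that it is within $8^{-m}$ of its Lagrange
interpolant at $m$ equally spaced nodes $\xi_\nu(y)$. This interpolant is
$$\sum_\nu g_i(y,\xi_\nu(y))\,l_\nu(s_k),$$
where the $l_\nu$ are fixed polynomials bounded by $m^m$. It remains to apply the
induction hypothesis simultaneously to all the functions of $y$ which have
appeared, with accuracy $e^{-S}m^{-m-2}$.
\end{proof}

\begin{corollary}\label{clos}
The following functions are tame:
\begin{enumerate}
\item a polynomial of degree at most $P$, with coefficients at most $e^P$, in a
short list of tame functions;
\item a simple $e^P$-Lipschitz function, bounded by $e^P$, of boundedly many tame
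functions;
\item the integral of a tame function with respect to some of its variables.
\end{enumerate}
\end{corollary}
\begin{proof}
The first claim follows from Lemma \ref{joint} and the second is immediate. For the
third it suffices to integrate a semialgebraic function in one variable $x$. Make
the subdivision of the preceding proof in $x$ itself. The end pieces contribute a
negligible amount. Integrating the interpolants on the inner pieces gives a sum of
polynomially many semialgebraic functions of $y$, to which Lemma \ref{joint}
applies.
\end{proof}

By the chain rule, the first two operations also preserve $C^j$-tameness, provided
in the second that the derivatives of the outer function up to order $j$ satisfy
the same bounds. We mollify with a fixed piecewise polynomial product kernel of
class $C^4$. The mollification of a tame function at a scale at least $e^{-P}$ is
then $C^3$-tame.

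Let $\delta$ be the largest power of $2$ not exceeding $e^{-(n+10)L}$. We say that a
statement holds \emph{on generic cubes} if there exist a thin set $Z\subset\R^k$ and
a $P$ such that it holds on every cube $Q$ whose side $h$ is a power of $2$ with
$$\delta\le h\le 1/P,\qquad \dist(Q,Z)\ge Ph.$$
A short list of statements which hold on generic cubes hold there simultaneously.
Since the possible values of $h$ form a short list, the statement and the set $Z$
may depend on $h$.

\begin{lemma}\label{poly}
On generic cubes, a tame function is within $\delta^2$ of a polynomial of degree at
most $P$.
\end{lemma}
\begin{proof}
We may assume that the function is simple. Take $Z$ from Lemma \ref{der}, and
interpolate at $m$ equally spaced nodes in each variable in turn. Each
interpolation operator has norm at most $m^{m+1}$, so the error is at most
$k\,m^{k(m+1)}e^P(4eh/\dist(Q,Z))^m$. This is small enough for some $m\le P$ as soon
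as $\dist(Q,Z)\ge100m^{2k}h$.
\end{proof}

\begin{lemma}\label{diag}
Let $H(y)\ge e^{-P}$ be a tame Hermitian matrix of size at most $P$. There are
$C^3$-tame matrices $U(y)$ and $\beta(y)$, with $\beta$ diagonal and
$\beta\ge e^{-P}$, such that on generic cubes $\beta$ is constant and
$$\|\nabla U\|\le1/h,\qquad|U\xi|\asymp|\xi|,\qquad
\langle HU\xi,U\xi\rangle\asymp|\beta\xi|^2 .$$
\end{lemma}
\begin{proof}
By Lemma \ref{joint}, on each open cell of a simple decomposition, $H$ is within
$e^{-S}$ of a Hermitian polynomial matrix $R(s(y))$ with $s$ analytic. Here
$S\le P$ is as large as we please. After adding a small constant matrix on each
cell, $R$ has distinct eigenvalues $\lambda_i$ outside a thin set.

Let the $i$-th column of $U_0$ be the first nonzero column of the adjugate of
$R-\lambda_i$, normalized. Then $U_0$ is unitary. Each of its entries is simple,
because its definition involves only the variables $y,s,\lambda_i$. Let $\beta_i$ be
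the power of $2$ with $\beta_i^2\le\lambda_i<4\beta_i^2$. On the thin set put
$U_0=\beta=1$.

Near a generic cube $\beta$ is constant and, by Lemma \ref{der},
$\|\nabla U_0\|\le1/h$. It suffices to mollify $U_0$ and $\beta$ at a sufficiently
small scale $e^{-P}$.
\end{proof}

\section{Lipschitz vector fields}\label{lip}

We shall apply (\ref{anti}) to vector fields along which given tame functions vary
slowly. The following theorem reduces their existence to a question about
boundedly many points.

\begin{theorem}[{\cite[Theorem 1.1]{fs}}]\label{sel}
Assign a nonempty compact convex subset of $\R^n$ to each point of a metric space.
Suppose that every subset with at most $2^n$ points admits a $\Lambda$-Lipschitz
selection. Then the whole space admits a $C\Lambda$-Lipschitz selection, where $C$
depends only on $n$.
\end{theorem}

Write $z=(y,x)\in\R^k\times\R^{n-k}$ with $k\ge1$, and let $\pi(z)=y$.

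\begin{proposition}\label{field}
Let $\sigma(y)=(y,a(y))$ be a bounded simple map, $(f_i)$ a short list of real
$C^2$-tame functions of $z$, and $C_0$ a constant depending only on $n$. The
following holds on generic cubes, with center $y_0$, for which
$\|\nabla a(y_0)\|\le2n$. On the ball $B(\sigma(y_0),C_0h)$ there are smooth vector
fields $X_1,\dots,X_k$ with
$$\pi_*X_b=\partial_b,\qquad|X_b|\le C,\qquad|\nabla X_b|\le\frac Ch,\qquad
|X_bf_i|\le\frac Ch(1+|f_i|).$$
\end{proposition}
\begin{proof}
Replacing $f_i$ by the functions $f_i(4^j+f_i^2)^{-1/2}$, $0\le j\le P$, we may
assume that $|f_i|\le1$. Choose $\eps=e^{-P}$ with
$\eps(1+\|f_i\|_{C^2})\le\delta^2$, and simple functions $\tilde f_i$, $p_i$ within
$\eps^2$ of $f_i$, $\nabla f_i$.

Fix $h$ and $b$. Give the ball $B_y:=B(\sigma(y),2C_0h)$ the metric in which
distinct points $z,z'$ are at distance $|z-z'|+\eps$. For $z\in B_y$ let
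$$\Gamma_y(z):=\Big\{X\in\R^n;\ |X-\partial_b\sigma(y)|\le\frac1{2k},\quad
|p_i(z)\cdot X|\le\frac1h\ \text{ for all }i\Big\}.$$
Call $y$ \emph{bad} if some $2^n$ points of $B_y$ admit no $h^{-1}$-Lipschitz
selection from these sets. The bad set is simple, and on it we can choose such
points as simple functions $z_j(y)$.

We claim that the center $y_0$ of a generic cube is not bad. Otherwise a
neighborhood of $y_0$ of radius $Ph$ is bad. Let $\rho_{jl}$ be the least power of
$2$ exceeding $|z_j-z_l|+\eps$. This is a simple function with at most $P$ values,
so we may assume that it is constant on that neighborhood. Apply Lemma \ref{der} to
the bounded simple functions
$$z_j,\qquad (z_j-\sigma)/h,\qquad(z_j-z_l)/\rho_{jl},\qquad\tilde f_i\circ z_j .$$
The velocities $Y_j:=\partial_bz_j(y_0)$ then satisfy
$$|Y_j-\partial_b\sigma(y_0)|\le C/P,\qquad|Y_j-Y_l|\le C\rho_{jl}/(Ph).$$
The difference quotient of $f_i\circ z_j$ with step $\eps$ in the $b$-th direction
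is at most $C/(Ph)+2\eps$. The second derivative of $f_i\circ z_j$ in that direction
is at most $C\|f_i\|_{C^2}h^{-2}$. Hence
$$|p_i(z_j)\cdot Y_j|\le C/(Ph)+C\le1/h.$$
Thus the $Y_j$ form a selection of the forbidden kind, and the claim follows.

Theorem \ref{sel} now gives a $Ch^{-1}$-Lipschitz selection on $B_{y_0}$. Restrict
it to an $\eps$-net and glue the values by a partition of unity at scale $\eps$. The
result is a smooth field $\tilde X_b$ with
$$|\tilde X_b-\partial_b\sigma(y_0)|\le\frac1{2k},\qquad
|\nabla\tilde X_b|\le\frac Ch,\qquad|\tilde X_bf_i|\le\frac2h.$$
The matrix with columns $\pi_*\tilde X_b$ is within $\frac12$ of the identity.
Multiplying the fields by its inverse gives the $X_b$.
\end{proof}

\section{Dirac operators with a semialgebraic mass}\label{mass}

Let $V$ be a mass of rank at most $L$ with $\|V\|_{C^2}\le e^L$. We assume that it
is the mollification, at a scale at least $e^{-L}$, of a semialgebraic mass of
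complexity at most $L$ and size at most $e^L$. These conditions persist when $L$ is
increased.

Put $\cC_k:=[-k-2,k+2]^n$, and let $\cH$ be the set of solutions of $D\psi=0$ with
$\|\psi\|_{C^2(\cC_{n+1})}\le1$. For a ball $B$ of radius $\rho$ we use the norm
$$[u]_B^2:=\rho^{-n}\int_B\big(|\nabla u|^2+\rho^{-2}|u|^2\big).$$
A list $(\varphi_j)$ of $\C^r$-valued functions \emph{resolves} $B$ if for every
$\psi\in\cH$ there are polynomials $p_j$, with degrees at most $P$ and coefficients
at most $e^P$, such that
$$\Big[\psi-\sum p_j\varphi_j\Big]_B\le e^{-L}.$$
Our lists always contain a basis of constant vectors. By Taylor's formula, the error
can then be made at most $C\rho$ on any ball of radius $\rho$. In particular, balls
of radius at most $ce^{-L}$ are resolved.

\begin{proposition}\label{ind}
For $-1\le k\le n$ there exist a closed simple set $\Sigma\subset\cC_{n+1}$ of
dimension at most $k$, and a short list of $C^3$-tame functions, which resolves
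every ball with center $z\in\cC_k$ and radius at most
$\min(1,\dist(z,\Sigma))/P$.
\end{proposition}
\begin{proof}
For $k=n$ take $\Sigma=\cC_{n+1}$. Assume the statement for some $k\ge0$, and apply
it with $(n+10)L$ in place of $L$. We obtain a set $\Sigma$, a list $(\varphi_j)$
and a value $P_0$ of $P$. The approximation error is at most $C\delta$, both on the
balls in the statement and on balls of radius $O(\delta)$. We shall deduce the
statement for $k-1$.

\paragraph{The sheets of $\Sigma$.}
Let $\pi$ be a projection onto $k$ of the coordinates, and write $z=(y,x)$
accordingly. Let $\Sigma^\pi$ be the set of points near which $\Sigma$ is a $C^1$
graph over $\R^k$ of slope less than $2n$. At a point where $\Sigma$ is a
$k$-dimensional manifold, the slope is at most $n$ for some $\pi$, namely the one
corresponding to the largest Pl\"ucker coordinate. The fibers of $\pi$ on
$\Sigma^\pi$ are finite, so $\Sigma^\pi$ is the union of the graphs of a short list
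of simple maps $a_\mu$. Near a generic cube each $a_\mu$, extended by zero, is
$2n$-Lipschitz.

Fix $\pi$ and one of these maps $a$, and put $\sigma(y)=(y,a(y))$. From now on we
consider only cubes $Q$ whose center $y_0$ lies in the domain of $a$ and satisfies
$\|\nabla a(y_0)\|\le n$ and $\dist(\sigma(y_0),\cC_{k-1})\le\frac12$. A bar will
denote mollification at scale $\delta$. On generic cubes, the tube
$$\cT:=\{(y,x);\ y\in Q,\ |x-\bar a(y)|\le2h\}$$
lies in a ball $B(\sigma(y_0),C_0h)$. We claim that on generic cubes
\begin{equation}\label{par}
\Sigma\cap B(\sigma(y_0),2C_0h)\subset\Sigma^\pi .
\end{equation}

Indeed, wherever possible choose a point
$z(y)\in(\Sigma\setminus\Sigma^\pi)\cap B(\sigma(y),2C_0h)$, as a simple function of
$y$. If this is possible at the center of a generic cube, it is possible nearby, and
Lemma \ref{der} gives $\|\nabla(z-\sigma)(y_0)\|\le C/P$. So $z$ parametrizes a
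$k$-dimensional submanifold of $\Sigma$ of slope less than $2n$. Such a submanifold
contains a regular point of $\Sigma$, which must lie in $\Sigma^\pi$. This
contradiction proves (\ref{par}).

It follows that
\begin{equation}\label{rho}
\varrho(z):=\min_\mu|x-a_\mu(y)|\le(2n+1)\dist(z,\Sigma)\qquad\text{on }\cT.
\end{equation}

\paragraph{Separation of variables.}
Let $0\le\theta\le1$ be a fixed semialgebraic radial function of class $C^4$, equal
to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Let $P_1=CP_0$
with $C$ large. For each $\mu$, each power of two $s\in[\delta,1]$ and each
$v\in n^{-1}\Z^{n-k}$ with $|v|\le5P_1$, define
$$\omega:=\chi_s\,\theta\Big(\frac{x-\bar a_\mu(y)}s-v\Big),\qquad
\chi_\delta:=1,\qquad
\chi_s:=1-\theta\Big(\frac{\bar\varrho}{P_1s}\Big)\ \text{ for }s>\delta.$$
These weights form a short $C^3$-tame list. On $\cT$, a weight can be nonzero only
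where $s\asymp\max(\delta,\bar\varrho/P_1)$. Their sum $\Omega$ is at least $1$ on
$\cT$, as one sees by taking the nearest sheet and the largest $s>\delta$ with
$2P_1s\le\bar\varrho$, or $s=\delta$ if there is none. So the functions
$\omega/\Omega$ form a partition of unity on $\cT$, and
$|\nabla(\omega/\Omega)|\le P/s$. We make them globally $C^3$-tame by modifying the
function $1/\Omega$ where $\Omega<1$.

Let $F=(F_j)$ be the short list of all products
$(\omega/\Omega)\,x^\alpha\varphi_l$ with $|\alpha|\le P$, and write
$\xi\cdot F=\sum\xi_jF_j$. We claim that for every $\psi\in\cH$ there is a smooth
vector function $u(y)$ on $Q$ with
\begin{equation}\label{sep}
\|\psi-u\cdot F\|_{H^1(\cT)}\le P\delta,\qquad\|u\|_{C^1}\le e^P .
\end{equation}

To see this, refine each $\omega/\Omega$ by a partition of unity in $y$ at scale $s$.
Each resulting function is supported in a ball of radius $Cs$ centered in $\cT$.
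Either $s=\delta$, or by (\ref{rho}) the induction hypothesis applies to this ball.
Glue the local approximations $\sum p_l\varphi_l$ with these functions, and expand
the $p_l$ in powers of $x$. Each ball contributes at most $P\delta s^{n/2}$ to the
$H^1$ error. For each weight there are at most $Cs^{-k}$ balls, with bounded
overlap. This proves (\ref{sep}).

If $k=0$, then $u$ is constant, and (\ref{sep}) shows that $F$ resolves all balls in
$\cT$ of radius at least $ce^{-L}$. In that case we put $\Phi=F$, $\cT_2=\cT$ and go
directly to the last step. Suppose now that $k\ge1$.

\paragraph{The reduced system.}
Choose $\kappa=e^{-P}$ so that $\kappa\|u\|_{C^1}\le\delta$ in (\ref{sep}), and an
integer $m_0\le P$ so that $2^{-m_0}\sup|F|\le\kappa$. Put
$\zeta:=\theta((x-\bar a(y))/h)^{m_0}$, and let $\|\cdot\|_y$ be the $L^2$ norm on
the slice over $y$.

By Corollary \ref{clos}, the Hermitian form
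$\|\zeta\,\xi\cdot F\|_y^2+\kappa^2|\xi|^2$ is tame. Lemma \ref{diag} gives matrices
$U_1,\beta_1$ for it. Define a list $F'$ by
$\xi\cdot F'=(U_1\beta_1^{-1}\xi)\cdot F$. Apply the lemma again, to the form
$\|\zeta\,\xi\cdot DF'\|_y^2+h^{-2}|\xi|^2$, and call the resulting matrices
$U_2,\beta$. Finally set $K:=U_1\beta_1^{-1}U_2$, and define the $C^3$-tame list
$\Phi$ by $\xi\cdot\Phi=(K\xi)\cdot F$. On generic cubes $\beta$ is constant, $K$ is
invertible, and
\begin{align}
|\xi|&\asymp\|\zeta\,\xi\cdot\Phi\|_y+\kappa|K\xi|,
\qquad\kappa\|\nabla K\|\le C/h,\label{n1}\\
|\beta\xi|&\asymp\|\zeta\,\xi\cdot D\Phi\|_y+|\xi|/h.\label{n2}
\end{align}
Here we used that $\beta_1\ge c\kappa$, and that the terms containing $\nabla U_2$
contribute $O(|\xi|/h)$ to (\ref{n2}).

For a vector function $w(y)$ let $Jw:=(\nabla w,\beta w)$ and
$$\cE(w):=\int_Q\Big(\|\zeta D(w\cdot\Phi)\|_y^2+\kappa^2|\nabla(Kw)|^2\Big)dy
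=\int_Q\langle A\,Jw,Jw\rangle\,dy .$$
The matrix $A(y)$ is tame. By (\ref{n1}) and (\ref{n2}) it satisfies $0\le A\le C$
on $Q$.

\paragraph{Ellipticity.}
We claim that on generic cubes
\begin{equation}\label{gar}
\|Jw\|\le PY,\qquad Y:=\cE(w)^{1/2}+\|w\|/h,\qquad w\in H_0^1(Q).
\end{equation}
We may take $w\in C_c^\infty(Q)$. Put $f_j:=\zeta\Phi_j$. Since
$\theta^{m_0-1}\le2\theta^{m_0}+2^{1-m_0}$, the choice of $m_0$ and (\ref{n1}) give
$\|\,|\nabla\zeta|\,\xi\cdot\Phi\|_y\le P|\xi|/h$. Hence $\|f_j\|_y\le C$ and
$\|Df_j\|_y\le P\beta_{jj}$. Moreover $\phi:=w\cdot f$ has compact support and
satisfies $\|D\phi\|\le PY$.

Apply Proposition \ref{field} to the real components of all the $f_j$ and $Df_j$,
and let $X=X_b$. Then
$$\|Xf_j\|_y\le P/h,\qquad\|XDf_j\|_y\le P\beta_{jj}/h .$$
Set $\phi':=(\partial_bw)\cdot f$. We have $Xw=\partial_bw$ and
$D\phi=-i\sum_{l\le k}\gamma_l(\partial_lw)\cdot f+w\cdot Df$. Therefore
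\begin{equation}\label{com}
\|X\phi-\phi'\|\le P\|w\|/h,\qquad\|XD\phi-D\phi'\|\le P\|Jw\|/h .
\end{equation}
Note also that $\|\phi'\|+\|X\phi\|+\|\phi\|/h\le P\|Jw\|$.

Now apply (\ref{anti}) to $\phi$ and pair with $\phi'$. This gives
$$2|\langle X\phi,\phi'\rangle|\le
|\langle\gamma(X)D\phi,\phi'\rangle|+|\langle\gamma(X)\phi,D\phi'\rangle|
+\frac Ch\|\phi\|\,\|\phi'\| .$$
The first and third terms on the right are at most $PY\|Jw\|$. In the second we
replace $D\phi'$ by $XD\phi$, using (\ref{com}), and integrate by parts. It is then
bounded by
$$C\big(\|X\phi\|+\|\phi\|/h\big)\|D\phi\|+P\|w\|\,\|Jw\|/h\le PY\|Jw\|.$$
Together with (\ref{com}) this gives $\|\phi'\|^2\le PY\|Jw\|$.

By (\ref{n1}) we have $\|\partial_bw\|\le C(\|\phi'\|+Y)$, and by (\ref{n2}) we have
$\|\beta w\|\le C(\|\nabla w\|+Y)$. Thus $\|Jw\|^2\le PY\|Jw\|+CY^2$, which proves
(\ref{gar}).

\paragraph{Regularity along $\Sigma$.}
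Assume now that $h\ge ce^{-L}$. Let $Q_1$ be the cube of side $h/P$ concentric with
$Q$. For $P$ large, (\ref{gar}) and the Poincar\'e inequality give
$\|Jw\|^2\le P\cE(w)$ on $H^1_0(Q_1)$. By Lemma \ref{poly}, on generic cubes $A$ is
within $\delta$ of a Hermitian polynomial matrix $\tilde A$ of degree at most $P$.
The corresponding form $\tilde\cE$ satisfies the same coercivity estimate.

Let $w^0:=K^{-1}u$, with $u$ from (\ref{sep}). Since $D\psi=0$, we have
$\cE(w^0)^{1/2}\le Pe^L\delta$, and (\ref{n1}) gives $\|w^0\|\le C$. Applying
(\ref{gar}) to a cut-off of $w^0$ we get $\|Jw^0\|_{L^2(Q_1)}\le P/h$. It follows
that $|\tilde\cE(w^0,w)|\le Pe^L\delta\|Jw\|$ for $w\in H^1_0(Q_1)$. The
Lax--Milgram lemma provides $w^1\in w^0+H^1_0(Q_1)$ with
$$\tilde\cE(w^1,\cdot)=0\ \text{ on }H^1_0(Q_1),\qquad
\|J(w^1-w^0)\|\le Pe^L\delta .$$

The function $w^1$ solves a strongly elliptic system, so it is smooth in the
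interior. Fix an integer $m$ of size $CL$. Choose $m+1$ equally spaced concentric
cubes decreasing from $Q_1$ to $\frac12Q_1$, numbered from $0$. Let $\nu_j$ be the
maximum over $|\alpha|=j$ of the $L^2$ norm of $J\partial^\alpha w^1$ on the $j$-th
cube. For a real cut-off function $\chi$ we have
$$\tilde\cE(\chi v)=\Re\,\tilde\cE(v,\chi^2v)+O\big(\|\,|\nabla\chi|\,v\|^2\big).$$
We use this with $v=\partial^\alpha w^1$, together with the differentiated equation.
The operator $J$ has constant coefficients, and Markov's inequality gives
$\|\partial^\alpha\tilde A\|\le(P/h)^{|\alpha|}$ for $\alpha\neq0$. Coercivity then
yields
$$\nu_j\le\sum_{i<j}(P/h)^{j-i}\nu_i\quad(1\le j\le m),\qquad\text{so}\qquad
\nu_m\le(2P/h)^m\nu_0 .$$

Let $Q_2\subset\frac12Q_1$ be a concentric cube of side $h_2$. Let $q$ be the
polynomial of degree at most $m$ such that $\partial^\alpha(w^1-q)$ has mean zero on
$Q_2$ for $|\alpha|\le m$. If $h_2=h/P$ with $P$ large enough, repeated use of the
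Poincar\'e inequality gives
$$\|J(w^1-q)\|_{L^2(Q_2)}\le(kh_2)^m\nu_m\le2^{-m}\nu_0\le\delta .$$
The coefficients of $q$ are at most $e^P$, because $\|q\|_{L^2(Q_2)}\le C$.

On $\cT_2:=\{y\in Q_2,\ |x-\bar a(y)|\le h\}$ we have $\zeta=1$. So the remainder
$R:=\psi-q\cdot\Phi$ satisfies $\|R\|+\|DR\|\le Pe^L\delta$ there. Let $B$ be a ball
of radius $\rho\ge ce^{-L}$ with $2B\subset\cT_2$. The interior estimate for the
flat Dirac operator gives
$$[R]_B\le Pe^{2L}\delta\rho^{-n/2}\le e^{-L}.$$
Thus $\Phi$ resolves $B$.

\paragraph{The new singular set.}
Let $Z_\pi$ be a thin set which serves for all the preceding statements about
generic cubes, for all sheets and all $h$. We include in it the boundaries of the
domains of the $a_\mu$ and the points where the $a_\mu$ are not analytic. Let
$\Sigma'$ be the union of the sets $\overline{\Sigma^\pi}\cap\pi^{-1}(Z_\pi)$ and
of the set where $\Sigma$ is not a $k$-dimensional $C^1$ manifold. It is closed and
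simple, and its dimension is less than $k$. The new list consists of the old one and
of all the lists $\Phi$.

Let $B=B(z,\rho)$, with $z\in\cC_{k-1}$ and
$ce^{-L}\le\rho\le\min(1,\dist(z,\Sigma'))/P_2$, where $P_2\ge2P_0$ will be large. If
$\dist(z,\Sigma)\ge P_0\rho$, the old list resolves $B$. Otherwise there is
$z_0\in\Sigma$ with $|z-z_0|\le P_0\rho$ and $\dist(z_0,\Sigma')\ge P_2\rho/2$. For
some $\pi$ and some sheet we have $z_0=\sigma(y_0)$, with slope at most $n$.
Following the sheet from $y_0$ to the nearest point of $Z_\pi$, we reach $\Sigma'$.
Hence $\dist(y_0,Z_\pi)\ge cP_2\rho$.

Choose a power of two $h\in[\rho,P\rho]$ so large that $2B\subset\cT_2$ for the cube
of side $h$ centered at $y_0$. This $P$ does not depend on $P_2$. If $P_2$ is large
enough the cube is generic, and so $B$ is resolved.
\end{proof}

\begin{theorem}\label{bez}
Let $V$ be a semialgebraic mass on $[0,1]^n$, of rank $r$ and complexity $\ell$,
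with $|V|\le T$. Let $\lambda,T\ge1$. Every subspace of $H^1_0((0,1)^n,\C^r)$ on
which $\|D\psi\|\le\lambda\|\psi\|$ has dimension at most
$$(\lambda+\ell+r+\log T)^C,$$
where $C$ depends only on $n$.
\end{theorem}
\begin{proof}
Extend $V$ periodically, and let $V'$ be its mollification at scale $\eps$. On each
unit segment parallel to an axis, the real components of $V$ have at most $\ell^C$
intervals of monotonicity. Hence $\|V-V'\|_{L^1}\le(\ell r)^CT\eps$. On our subspace
$\|\psi\|_{H^1}\le C(\lambda+T)\|\psi\|$, so the H\"older and Sobolev inequalities
give
$$\|(V-V')\psi\|\le C\|V-V'\|_{L^{n+2}}\|\psi\|_{H^1}\le\|\psi\|$$
for $\eps=(\lambda\ell rT)^{-C}$. Let $D'$ be the operator with mass $V'$ on
$\R^n/\Z^n$. By the min-max principle, it suffices to bound the dimension of its
spectral subspace for $[-\lambda-1,\lambda+1]$.

For $\psi$ of norm $1$ in that subspace, $\Psi:=(e^{-x_0D'}\psi,0)$ is annihilated by
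$$\begin{bmatrix}0&D'-\partial_0\\D'+\partial_0&0\end{bmatrix}.$$
This is a Dirac operator on $\R^{n+1}$ with a mass of rank $2r$. Take
$L=C(\lambda+\ell+r+\log T)$. Interior estimates on balls of radius
$(1+\|V'\|_{C^2})^{-1}$ show that $e^{-L/2}\Psi$ belongs to the corresponding set
$\cH$.

Apply Proposition \ref{ind} in dimension $n+1$ with $k=-1$, so that $\Sigma$ is
empty, and cover $[0,1]^{n+1}$ by $P$ resolved balls. Then every $\Psi$ is within
$Pe^{-L/2}$, in $L^2([0,1]^{n+1})$, of a fixed space of dimension at most $P$. Since
$\|\Psi\|\ge e^{-\lambda-1}$, the orthogonal projection onto that space is injective
on the space of all $\Psi$.
\end{proof}

\section{Submanifolds of Euclidean space}\label{sub}

We now realize the Dirac operator of a submanifold as the low energy part of a flat
operator with a mass, following the idea of \cite{witm,bz}. Only approximate
eigenfunctions are needed.

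Let $W\subset\R^n$ be a closed submanifold, and let $\tau(w)$ be the orthogonal
projection onto $T_wW$. Let $\cS\to W$ be a Hermitian Clifford module with a
compatible connection. Assume that, as a Hermitian bundle with connection, $\cS$ is
the image of a smooth family $\Pi(w)$ of orthogonal projections of $\C^q$, with the
connection $\nabla=\Pi\,d$. In this section constants depend on $n$ and $q$.

\begin{proposition}\label{emb}
There is a constant $C_1$ with the following property. Let $T\ge2$, and suppose that
\begin{enumerate}
\item the reach of $W$ is at least $1/T$, and the first two covariant derivatives of
the matrix functions $\tau$ and $\Pi$ are bounded by $T$;
\item the graph of $(\tau,\Pi)$ is within Hausdorff distance $T^{-C_1}$ of a
semialgebraic set of complexity $\ell$.
\end{enumerate}
If $1\le\lambda\le T$ and $W$ is covered by $m$ cubes of side $1/\lambda$, then the
Dirac operator of $\cS$ has at most $m(\ell+\log T)^C$ eigenvalues in
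$[-\lambda,\lambda]$.
\end{proposition}
\begin{proof}
Clifford multiplication $\Lambda T^*W\otimes\cS\to\cS$ is parallel, Clifford linear
and surjective. The Dirac operator is therefore a direct summand of
$d^\nabla+(d^\nabla)^*$. So it suffices to bound the dimension of the spectral
subspace of the latter operator for $[-\lambda,\lambda]$. Let $\omega$ belong to this
subspace. The Weitzenb\"ock formula gives $\|\nabla\omega\|\le T^C\|\omega\|$.

On $\Lambda\C^n\otimes\C^q$ the operator $d+d^*$ is a flat Dirac operator. Its
Clifford matrices anticommute with $\hat c(v):=v\wedge{}+\iota_v$ and with the parity
operator $\Theta$. Let $p$ be the nearest point projection onto $W$, and
$v(z):=z-p(z)$. For $|v|\le1/4T$ define
\begin{equation}\label{V}
V:=\mu\,\hat c(v)\otimes1+\mu'\,\Theta\otimes(1-\Pi\circ p).
\end{equation}
Cut $V$ off by a piecewise linear function of $|v|$, so that it vanishes for
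$|v|\ge1/2T$. Put $\phi:=\chi(T|v|)e^{-\mu|v|^2/2}p^*\omega$, where $\chi$ is a fixed
cut-off function supported in $[0,\frac14]$ and equal to $1$ near $0$.

We have $d^\nabla p^*\omega=p^*d^\nabla\omega$ and $\iota_vp^*\omega=0$. Moreover
$(d^\nabla)^*p^*\omega=p^*(d^\nabla)^*\omega$ at the points of $W$. Indeed, in an
adapted frame the normal terms of $-\sum\iota_{e_j}\nabla_{e_j}$ vanish, because
$p^*\omega$ annihilates the vectors tangent to the fibers of $p$. The tangential terms
differ from the intrinsic ones by
$\pm\sum\II(e_i,e_j)\wedge\iota_{e_i}\iota_{e_j}\omega$, which is zero by the symmetry
of the second fundamental form. Away from $W$ the two sides differ by at most
$T^C|v|(|\omega|+|\nabla\omega|)$. The derivative of the Gaussian cancels the term
$\mu\,v\wedge\phi$. So for $\mu=T^C$ we obtain
$$\|\Pi D\phi\|\le C\lambda\|\phi\|.$$

The other component $\phi_1:=(1-\Pi)D\phi$ depends only on $\phi$ and on the first
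derivatives of $\Pi\circ p$. Hence $\|\phi_1\|_{H^1}\le T^C\|\phi\|$, independently of
$\mu'$. If $\mu'$ is a large enough power of $T$, then
$\tilde\phi:=\phi-\Theta\phi_1/\mu'$ satisfies
$\|D\tilde\phi\|\le C\lambda\|\tilde\phi\|$. The map $\omega\mapsto\tilde\phi$ is
linear and injective.

Next we make $V$ semialgebraic. Given $z$, choose if possible a point $(w,\tau,\Pi)$
of the approximating set with $|z-w|\le3/4T$ and $|\tau(z-w)|\le CT^{-C_1}$. Define
$\tilde V(z)$ by (\ref{V}) and the same cut-off, using $v=z-w$ and the Hermitian part
of this $\Pi$. If there is no such point, put $\tilde V(z)=0$. Then $\tilde V$ is a
semialgebraic mass of complexity $\ell^C$ and size $T^C$. Since $V$ is
$T^C$-Lipschitz, we have $|V-\tilde V|\le1$ when $C_1$ is large. So we may replace
$V$ by $\tilde V$.

Finally, take a partition of unity $\sum\chi_j^2=1$ subordinate to a lattice of
overlapping cubes of side $1/\lambda$. At most $Cm$ of these cubes meet the supports
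of the $\tilde\phi$, and
$\sum\|D(\chi_j\tilde\phi)\|^2\le C_2\lambda^2\|\tilde\phi\|^2$ for some constant
$C_2$. By Theorem \ref{bez}, rescaled, the form
$\|D\psi\|^2-C_2\lambda^2\|\psi\|^2$ is positive definite on a subspace of $H^1_0$ of
each cube of codimension at most $(\ell+\log T)^C$. A function $\tilde\phi$ with all
the $\chi_j\tilde\phi$ in these subspaces must vanish.
\end{proof}

The projection $\Pi$ is supplied by an explicit form of the construction of
Narasimhan and Ramanan \cite{nr}.

\begin{lemma}\label{NR}
Suppose that, in each of finitely many unitary trivializations of $\cS$, the
connection form is $\sum_{l=1}^sB_l\,g_l\,dh_l$. Here the $B_l$ are constant
skew-Hermitian matrices, and $g_l,h_l$ are real functions with a given bound. Let
$\sum\chi_a^2=1$ be a subordinate partition of unity. Then one can take for $\Pi$ a
fixed smooth semialgebraic function of the $g_l$, the $h_l$, the $\chi_a$ and the
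transition matrices.
\end{lemma}
\begin{proof}
For a large integer $K$ put
$$e_l:=\Big(\frac{1+ih_l}{1-ih_l}\Big)^K,\qquad
R_{l,\pm}:=\frac1{2s}\mp\frac{i(1+h_l^2)g_lB_l}{4K}>0 .$$
Let $j_a$ be the column with blocks $R_{l,\pm}^{1/2}e_l^{\pm1}$, formed in the $a$-th
trivialization. We have $\sum R_{l,\pm}=1$, and each $R_{l,\pm}$ commutes with its
differential. Hence $j_a^*j_a=1$ and $j_a^*dj_a=\sum B_lg_l\,dh_l$. So
$j:=\bigoplus\chi_aj_a$ is an isometric embedding of $\cS$ with
$j^*\circ d\circ j=\nabla$, and we take $\Pi=jj^*$.
\end{proof}

\begin{corollary}\label{alg}
Let $W$ be a smooth compact real algebraic hypersurface of degree $d$ in the unit
ball of $\R^n$, with the induced metric and spin structure. Suppose that its reach is
at least $1/T$ and that $|\nabla\II|\le T$, where $T\ge2$. Then the space of harmonic
spinors on $W$ has dimension at most $(d+\log T)^C$, where $C$ depends only on $n$.
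\end{corollary}
\begin{proof}
The spinor bundle of $\R^n$ restricts to one or two copies of that of $W$. In this
trivialization the connection form is $\pm\frac12\sum_{i\ne j}c_ic_j\nu_i\,d\nu_j$,
where $\nu$ is the unit normal and the $c_i$ are the Clifford generators. The graph
of $\nu$ has complexity at most $d^C$. Now apply Lemma \ref{NR} and Proposition
\ref{emb}.
\end{proof}

\section{The adiabatic limit: upper bounds}\label{upper}

We return to the metrics (\ref{gt}). Constants may now depend on the data $N$, $g$,
$E$, $M$, $g^M$, $f$. We say that the data are \emph{analytic} if all of them,
including the metric and the connection of $E$, are real-analytic.

\begin{theorem}\label{count}
For every smooth map $f$ and every $\eps>0$ there is $C_\eps$ such that
$$\cN_t(\lambda)\le C_\eps\,t^{-\eps}\lambda^{\dim M},\qquad1\le\lambda\le1/t.$$
For analytic data, $C_\eps t^{-\eps}$ can be replaced by $C|\log t|^C$.
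\end{theorem}
\begin{proof}
By Nash's theorem \cite{nash} there are isometric embeddings $\imath:N\to\R^{n_1}$
and $M\subset\R^{n_2}$, which are analytic if the data are. The embedding
$I_t:=(t\imath,f)$ induces the metric $t^2g_t$. Its image $W_t$ therefore has Dirac
operator $D_t/t$. Since $W_t$ lies within $Ct$ of $\{0\}\times M$, it is covered by
$C\lambda^{\dim M}$ cubes of side $1/\lambda$.

Two points of $N$ at distance $d$ span a chord of $W_t$ of length at least $ctd$,
whose normal component is at most $Cd^2$. So the reach of $W_t$ is at least $ct^2$.

Write $t^2g_t=g(G_t\cdot,\cdot)$, so that $t^2\le G_t\le C$. The map $G_t^{-1/2}$
identifies the orthonormal frame bundles of the two metrics, and hence their spinor
bundles, without changing the transition functions. A fixed local $g$-orthonormal
frame $(e_i)$ gives unit vectors $e_i^t:=dI_t(G_t^{-1/2}e_i)$ in Euclidean space. In
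this frame the spin connection form is
$\frac14\sum_{i\neq j}\langle de_i^t,e_j^t\rangle c_ic_j$. This has the shape required
in Lemma \ref{NR}, with bounds independent of $t$, and so does the connection form of
$E$. Let $\Pi_t$ be the resulting projection, and $\tau_t$ the tangent projection of
$W_t$.

On each of finitely many coordinate cubes we now have
$$(I_t,\tau_t,\Pi_t)(x)=\Xi(t,\varphi(x)),$$
where $\varphi$ is a fixed smooth vector function and $\Xi$ is a fixed semialgebraic
map. Within a distance $t^C$ of the range of $\varphi$, the first two derivatives of
$\Xi(t,\cdot)$ are bounded by a power of $1/t$. So the first condition of Proposition
\ref{emb} holds with $T=t^{-C}$.

For the second condition, approximate $\varphi$ in $C^1$ by a polynomial, with error
a sufficiently high fixed power of $t$. By Jackson's theorem the degree can be taken
to be $O(t^{-\eps})$ for every $\eps>0$. In the analytic case, choose analytic charts
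and frames and a partition of unity of Gevrey class $2$. The degree can then be taken
to be $O(|\log t|^2)$. The complexity $\ell$ is polynomial in this degree, and
Proposition \ref{emb} gives the result.
\end{proof}

\begin{theorem}\label{eta}
Let $\dim N$ be odd. For every smooth map $f$ and every $\eps>0$,
$$\eta(D_t)=O(t^{-\eps})\qquad\text{as }t\to0.$$
For analytic data, $\eta(D_t)=O(|\log t|^C)$, and $\exp(-i\pi\oeta(D_t))$ has a limit
as $t\to0$.
\end{theorem}
\begin{proof}
Call a function of $t$ \emph{slow} if it satisfies the asserted bound. Let $\chi$ be
a Gevrey function of class $2$ on $S^1=\R/2\pi\Z$, equal to $0$ on $[-1,1]$ and to $1$
on $[\pi-1,\pi+1]$. On $N':=N\times S^1$ consider the map and the metric
$$f'(x,s):=(\chi(s)f(x),e^{is})\in\R^{n_2}\times\C,\qquad
g_t':=t^2(g+ds^2)+|df'|^2 .$$
The proof of Theorem \ref{count} applies to $f'$. It shows that the Dirac operator
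$D_t'$ of $g_t'$ has a slow number of eigenvalues in any fixed interval.

Near $s=0$ the metric $g'_t$ is a product with cross-section $t^2g$, and near $s=\pi$
it is a product with cross-section $t^2g_t$. The eta invariant does not change under
scaling. So the Atiyah--Patodi--Singer theorem \cite{aps} on $N\times[0,\pi]$ gives
\begin{equation}\label{aps}
|\eta(D_t)|\le2\,|\mathrm{index}|+2\,\Big|\int_{N\times[0,\pi]}\hat A(g_t')\ch(E)\Big|
+\dim\ker D_t+C .
\end{equation}
The third term is slow by Theorem \ref{count}.

On a collar, an element of the kernel or of the cokernel of the boundary problem is a
sum of modes which do not increase in the outward direction. It therefore extends, as
a solution, to the adjoining collar in $N'$, and its norm there is at most its norm on
the inner collar. Cutting it off on the outer collars gives a spinor $\Psi$ on $N'$
with $\|D_t'\Psi\|\le C\|\Psi\|$. By the min-max principle the kernel and the cokernel
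have slow dimensions, so the index is slow.

The form $\hat A(g_t')$ is the pull-back of a fixed form on a Grassmannian by the Gauss
map $\tau_t'$ of the embedding of $N'$. In a coordinate cube, the integrand in
(\ref{aps}) is thus bounded by a constant times the sum of the absolute values of the
minors of $d\tau_t'$, including the empty minor. Replace $\tau'_t$ by the semialgebraic
$C^1$ approximation from the preceding proof, of slow complexity $\ell$. This changes
the minors by $O(1)$. Each minor is now the Jacobian of a semialgebraic map into a
fixed bounded set, obtained by adjoining some coordinates to some components of the
approximation. Almost every fiber of this map has at most $\ell^C$ points. By the area
formula the integral is slow, and the bounds on $\eta(D_t)$ follow.

For the last statement, regard $\tau_t(x)$ as a map $\tau$ on $N\times(0,\frac12]$. The
pulled back connection restricts to the Levi-Civita connection on each slice. The
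variation formula of \cite{aps} therefore reads
$$\oeta(D_{t_2})-\oeta(D_{t_1})\equiv
\pm2\int_{N\times[t_1,t_2]}\tau^*\hat A\wedge\ch(E)\pmod{2\Z}.$$
For analytic data the graph of $\tau$ is a relatively compact subanalytic set, so the
finite fibers of its projections have bounded cardinality. The area formula shows that
the integral converges absolutely as $t_1\to0$.
\end{proof}

A similar use of the Gauss map, for Quillen metrics, appears in \cite{yos}.

\section{The adiabatic limit: divergence}\label{div}

The smooth case of Theorem \ref{eta} cannot be improved. The example below rests on
the relation between the spectral asymmetry in dimension one and the winding of a
complex mass, which goes back to Goldstone and Wilczek \cite{gw}.

\begin{theorem}\label{sharp}
Let $\omega(t)\ge0$ satisfy $\omega(t)=O(t^{-\eps})$ for every $\eps>0$. Consider the
flat torus $T^2\times S^1$, fibered over $S^1$. Its trivial line bundle has a smooth
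unitary connection for which $|\eta(D_t)|\ge\omega(t)$ for all small $t$.
\end{theorem}
\begin{proof}
Take all circles of length $2\pi$, with the trivial spin structure, and put
$T=(1+t^{-2})^{1/2}$. For a smooth function $z=\alpha+i\beta$ on $S^1$ with
$|z|\le\frac14$, consider the connections $d+is(\alpha\,dx+\beta\,dy)$, $0\le s\le1$.
On the Fourier mode $k\in\Z+i\Z$ of the fiber, $TD_t$ acts as
$$\begin{bmatrix}-i\partial_\theta&\overline m\\m&i\partial_\theta\end{bmatrix},
\qquad m:=T(k+sz).$$
For $k\ne0$ and $T$ large this operator is invertible, since its square is at least
$T^2/2-CT$. At $s=0$ the eta invariant vanishes, and its local variation in $s$ is a
Chern--Simons integral independent of $t$. So at $s=1$ the eta invariant is, up to
sign and a bounded error, twice the spectral flow of the mode $k=0$.

The eigenspaces of that mode are spanned by solutions of the form $(u,\overline u)$.
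For the eigenvalue $\lambda$, the angle $\vartheta=\arg u$ satisfies
\begin{equation}\label{pru}
\vartheta'=\lambda-|m|\cos(\arg m+2\vartheta).
\end{equation}
By continuity from $s=0$, there are two eigenvalue branches for each winding number of
$u$. The increment of $\vartheta$ around the circle increases with $\lambda$, and it
changes by less than $\pi$ when the initial value is changed. Let $\Delta$ be this
increment for some solution with $s=1$ and $\lambda=0$. Then the spectral flow has
absolute value $|\Delta|/\pi+O(1)$.

We now choose $z$. Put $\Omega(T):=10\,\omega(t)+\log T$ for $T\ge T_0$, with $T_0$
large. The function $\rho_0(v):=\sup\{1/T;\ \Omega(T)\ge v\}$ is positive and rapidly
decreasing. Convolve $v\mapsto\sup_{w\ge v}w^{10}\rho_0(w)$ with a smooth probability
density supported in $[0,1]$, and divide by $v^{10}$. For $v\ge2$ we obtain a function
$\rho\ge\rho_0$, rapidly decreasing with all its derivatives, such that $v^{10}\rho(v)$
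is nonincreasing. Set
$$z(\theta):=\theta^{-2}\rho(1/\theta)\,e^{i/\theta}\qquad\text{for small }\theta>0.$$
Continue $z$ without zeros until its argument has become constant. Then let it decrease
to zero with that argument, and keep it zero up to $\theta=2\pi$. The result is smooth
on $S^1$.

Define $R$ by $2T\rho(R)=1$. Since $T\rho(\Omega(T))\ge1$, we have $R\ge\Omega(T)$. For
large $T$ we have $2|m|\ge|(\arg m)'|$ on $[1/R,2\pi]$. By (\ref{pru}), on this interval
the function $\arg m+2\vartheta$ cannot cross $2\pi\Z$ upwards or $\pi+2\pi\Z$
downwards. So $\vartheta$ increases there by $R/2+O(1)$. On $[0,1/R]$ it changes by at
most
$$T\int_R^\infty\rho(v)\,dv\le\frac{T\rho(R)R}9=\frac R{18}.$$
Hence $\Delta\ge R/3$ for large $T$, and
$|\eta(D_t)|\ge\frac{2R}{3\pi}-O(1)\ge\omega(t)$.
\end{proof}

\section{Closing remarks}\label{rem}

Theorem \ref{sharp} shows that the passage to the exponential in the holonomy theorems
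of \cite{bf,mor} cannot be avoided for smooth non-invertible families. Theorem
\ref{eta} bounds the integer which is lost in that passage, for Dirac operators over
any base.

The anticommutation of $V$ with the $\gamma_j$ enters Proposition \ref{ind} only through
(\ref{anti}), and it cannot be dropped. A constant magnetic field of strength $T$ in the
plane has a linear potential, and it produces a number of approximate zero modes
proportional to $T$ in the unit square. The connection of $E$ causes no such difficulty
because it does not depend on $t$, so that Lemma \ref{NR} turns it into a projection of
low complexity.

We do not know whether the factor $\log T$ can be removed from Theorem \ref{bez}, nor
whether $\eta(D_t)$ is bounded for analytic data. We have also not identified the limit
in Theorem \ref{eta} when $f$ has singular fibers. Finally, the exponent $C$ which comes
out of the induction is very large, and we have made no attempt to estimate it.

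\end{document}
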